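\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\def\la{\lambda}
\def\CC{\mathbb C}
\def\NN{\mathbb N}
\def\GG{\mathbb G}
\def\cL{\mathcal L}
\def\cP{\mathcal P}
\def\cX{\mathcal X}
\def\cZ{\mathcal Z}
\def\cH{\mathcal H}
\def\cS{\mathcal S}
\def\pol{\mathsf e}
\DeclareMathOperator{\dinv}{dinv}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\bal}{bal}
\DeclareMathOperator{\touch}{touch}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\init}{in}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thrm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Modules for the shuffle theorems]{Modules for the compositional shuffle theorem and for paths under any line}
\author{Claude}
\date{Autonomous unpublished manuscript}

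\begin{abstract}
We construct a chain of ideals in the ring of diagonal coinvariants with one step for each Dyck path, and prove that each step contributes the parking functions supported on that path. In particular, the functions $\nabla C_\alpha$ of Haglund, Morse and Zabrocki are the characters of a filtration of this ring. The same construction gives a bigraded $\CC[x,y]\rtimes S_n$-module for the shuffle theorem under any line, and so for every rectangular shuffle theorem, coprime or not. We prove that this module carries a compatible action of $GL_2$. Hence every Schur coefficient of these shuffle functions is itself Schur positive in $q,t$.
\end{abstract}
\maketitle

\section{Introduction}

The shuffle conjecture \cite{HHLRU05} began as a statement about a module. Haiman \cite{Hai02} had shown that the ring $R_n$ of diagonal coinvariants has Frobenius series $\nabla e_n$, and the conjecture wrote this series as a sum of LLT polynomials, one for each Dyck path. Haglund, Morse and Zabrocki \cite{HMZ12} split $e_n$ into Hall--Littlewood functions $C_\alpha$ and predicted that $\nabla C_\alpha$ collects the paths whose returns to the diagonal are prescribed by $\alpha$.

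Carlsson and Mellit \cite{CaMe18} proved the conjecture in this refined form. It has since been extended to rectangles \cite{BGLX16,Mel21}, to paths under an arbitrary line \cite{BHMPS23}, and to decorated paths \cite{BGLQZ26}. Expansions in the $C_\alpha$ continue to yield new positivity theorems \cite{QiZh26}. All of these results are identities of symmetric functions, and they leave two questions about modules.

The first is whether the decomposition of $\nabla e_n$ by compositions, or by paths, reflects the structure of the ring $R_n$. The second is what replaces $R_n$ for other lines. Since $GL_2$ acts on $R_n$, each Schur coefficient of $\nabla e_n$ is a sum of Schur polynomials in $q,t$. This stronger positivity is expected for all rectangles and all lines; see \cite{Ber17,BeMa23,GaLa23} for conjectures of this kind. It follows from \cite{Hai02} for $\nabla^me_n$ and from the work of Ma \cite{Ma24} on Cherednik algebras for coprime rectangles. For the coefficients of hook shapes it is accessible through link homology \cite{CGHM24,GHM24}. To our knowledge the general case has been open, even for rectangles.

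We answer both questions with one construction. Following Feigin and Loktev \cite{FeLo04}, we view $R_N$ as the associated graded space of the span of the monomials $z^f$, where $f$ runs over parking functions. Any set of paths then determines a subspace of $R_N$. Theorem~\ref{main} says that, for the lower sets of a simple partial order, the grading on this subspace is given by the dinv statistic. Taking the main diagonal as the line produces the compositional filtration (Corollary~\ref{comp}). Taking all the paths under another line produces a module for that line, and Theorem~\ref{gl2} gives it an action of $GL_2$.

To prove these results we identify $R_N$ with the homology of a variety of flags attached to the subschemes of one fat point in the plane. The various dinv statistics come from different cell decompositions of one ambient space. The action of $GL_2$ comes from letting reduced points fall into the fat point. The proof of Theorem~\ref{main} uses neither \cite{Hai02} nor any shuffle theorem, so it also derives the parking function formula for $R_n$ directly.

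Several ingredients come from earlier work. Hikita \cite{Hik14} found the summands of the shuffle formula in the homology of an affine Springer fiber. Carlsson and Oblomkov \cite{CaOb18} related that homology to $R_n$, and Lemma~\ref{upper} is modelled on their descent filtration. Our varieties are different. They lie in the parabolic flag Hilbert schemes of \cite{CGM20}, and the relation between dinv and cells of the punctual Hilbert scheme appears in \cite{GoMa13}. The correspondences in Proposition~\ref{FG} are of the kind used by Gorsky, Simental and Vazirani \cite{GSV20} for Hilbert schemes of curves.

\section{Definitions and notation}

\subsection{Combinatorics}

We number the rows of a partition $\la=(\la_0,\la_1,\ldots)$ from $0$, and identify its boxes with the monomials $u^iv^j$, $0\le i<\la_j$. Arms are measured in the $u$ direction and legs in the $v$ direction. The staircase is $\delta_N=(N-1,\ldots,1,0)$.

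Fix a line $\kappa x+y=r$, with $\kappa>0$ irrational and $r\ge1$. Put $n=\lfloor r\rfloor$ and let
$$\tau=\{u^iv^j:\kappa(i+1)+(j+1)\le r\}$$
be the partition under the line. Lattice paths under the line correspond to partitions $\la\subseteq\tau$, and the area of the path $\la$ is $|\tau|-|\la|$. The \emph{height} of a monomial is $h(u^iv^j)=\kappa i+j$. Distinct monomials have distinct heights, and $\tau$ consists of the $|\tau|$ lowest monomials. The height of row $j$ of $\la$ is $h_j=\kappa\la_j+j$. Note that
\begin{equation}\label{low}
h_j\le r-1<n\qquad(\la\subseteq\tau,\ 0\le j<n).
\end{equation}

A box with arm $a$ and leg $l$ is \emph{balanced} if $l<\kappa(a+1)$ and $\kappa a<l+1$. Let $\bal(\la)$ be the number of balanced boxes. A \emph{labelling} of $\la$ is a word $w_0\cdots w_{n-1}$ in the positive integers with $w_j>w_{j+1}$ whenever $\la_j=\la_{j+1}$. We set
$$\inv(w)=\#\{(j,k):0<h_k-h_j<1,\ w_k\ge w_j\},\qquad \dinv(w)=\bal(\la)-\inv(w).$$

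For $f\in\NN^n$, let $\la=\la(f)$ be its decreasing rearrangement. There is a unique labelling $c_0\cdots c_{n-1}$ of $\la$ by $1,\ldots,n$ such that $f_{c_j}=\la_j$. We write $\inv(f)$ and $\dinv(f)$ for its statistics, and say that car $c_j$ has height $h_j$. A composition $\mu\models n$ cuts $1,\ldots,n$ into consecutive blocks. We call $f$ \emph{$\mu$-sorted} if the heights of the cars decrease along each block. Each orbit of the Young subgroup $S_\mu$ contains exactly one $\mu$-sorted vector.

For $\la,\la'\subseteq\tau$, write $\la'\trianglelefteq\la$ if, for every $c$, the partition $\la'$ has no more boxes of height $\ge c$ than $\la$ has. This is a partial order, and $\la'\subseteq\la$ implies $\la'\trianglelefteq\la$. A \emph{lower set} will always mean a lower set of $\{\la:\la\subseteq\tau\}$ for $\trianglelefteq$.

\begin{remark}\label{classical}
The \emph{classical case} is $r=n$ with $\kappa$ slightly less than $1$, so that $\tau=\delta_n$. Here $\la$ is the Dyck path with $a_i=i-1-\la_{n-i}$ cells in its $i$th row. The statistic $\bal(\la)$ is the dinv of that path (see \cite{Hag08}), and labellings and $\dinv(w)$ agree with those of \cite{HMZ12}. The composition $\touch(\la)\models n$ records the gaps between the rows with $a_i=0$. The $n-1$ highest boxes of $\delta_n$ are its corners. Listed from the highest, they belong to $\la$ exactly when $a_2=0$, $a_3=0,\ldots,a_n=0$ respectively.

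More generally, $r=n$ with $\kappa$ slightly less than $n/m$ gives the paths in the $m\times n$ rectangle, with the statistics of \cite{BGLX16}.
\end{remark}

\subsection{Symmetric functions}

For $\la\subseteq\tau$ put
$$G_\la[X;q]=\sum_w q^{\dinv(w)}X_{w_0}\cdots X_{w_{n-1}},\qquad
\cS_\tau[X;q,t]=\sum_{\la\subseteq\tau}t^{|\tau|-|\la|}G_\la[X;q],$$
where $w$ runs over the labellings of $\la$. The function $G_\la$ is an LLT polynomial up to normalization, so it is symmetric. Standardizing equal letters in increasing order of height expands it in fundamental quasisymmetric functions. Applying $\omega$ then gives, as in \cite{HHLRU05},
\begin{equation}\label{emu}
\langle G_\la,e_\mu\rangle=\sum_{\substack{\la(f)=\la\\ f\ \mu\text{-sorted}}}q^{\dinv(f)}.
\end{equation}

We quote two shuffle theorems. In the classical case, Carlsson and Mellit \cite{CaMe18} proved that
\begin{equation}\label{CM}
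\nabla C_\alpha=\sum_{\touch(\la)=\alpha}t^{\binom n2-|\la|}G_\la,
\end{equation}
with $C_\alpha$ as in \cite{HMZ12}. For any line, the main theorem of \cite{BHMPS23} expresses $\cS_\tau$ as a Negu\c t element of the elliptic Hall algebra applied to $1$. We need only its consequence
\begin{equation}\label{sym}
\cS_\tau[X;q,t]=\cS_\tau[X;t,q].
\end{equation}

The ring $R_N$ is the quotient of $\CC[x_1,\ldots,x_N,y_1,\ldots,y_N]$ by the ideal $\mathfrak I$ generated by the sums $\sum_ix_i^ay_i^b$ with $a+b>0$. In Hilbert and Frobenius series, $q$ records the degree in $x$ and $t$ the degree in $y$. The group $GL_2$ acts on $R_N$, with raising operator $\pol=\sum_iy_i\,\partial/\partial x_i$. We write $\chi(\cdot)$ for the indicator of a statement.

\section{A family of subspaces of the diagonal coinvariants}

Let $V\subset\CC[z_1,\ldots,z_N]$ be the span of the monomials $z^f$ with $\la(f)\subseteq\delta_N$, and let $V_d$ be its part of degree $d$. Put $\partial_i=\partial/\partial z_i$, $\vartheta_i=z_i\partial_i$ and $\Delta=\prod_{i<j}(z_i-z_j)$. Define
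$$F_eV=\operatorname{span}\{\vartheta^b\partial^a\Delta:\ a,b\in\NN^N,\ |b|\le e\}.$$
Polynomials in the $\vartheta_i$ separate the monomials of $\Delta$, and the derivatives of those monomials span $V$. So the spaces $F_eV$ exhaust $V$.

Since $[\partial_i,\vartheta_i]=\partial_i$, the associated graded space $\gr V$ is a $\CC[x,y]$-module generated by $\Delta$, with $x_i$ acting as $\vartheta_i$ and $y_i$ as $\partial_i$. The polynomial $\sum_i\vartheta_i^a\partial_i^b\Delta$ is alternating of degree $\binom N2-b$. It is therefore zero if $b>0$ and a multiple of $\Delta$ if $b=0$. This gives the surjection of Feigin and Loktev \cite{FeLo04},
\begin{equation}\label{FL}
R_N\longrightarrow\gr V,\qquad 1\longmapsto\Delta.
\end{equation}
It sends bidegree $(e,\binom N2-d)$ onto $F_eV_d/F_{e-1}V_d$. It is $S_N$-equivariant once the permutation action on $V$ is twisted by the sign.

The next lemma is a consequence of \cite{Hai02} and \cite{CaMe18}. We give a short direct proof. The polynomials $r_k$ in it are analogues of those in \cite{AHHM19}.

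\begin{lem}\label{upper}
The map \eqref{FL} is an isomorphism, and
$$\dim F_eV_d=\#\{f:\la(f)\subseteq\delta_N,\ |f|=d,\ \dinv(f)\le e\},$$
where $\dinv$ is the classical statistic.
\end{lem}

\begin{proof}
For $a\in\NN^N$ put $\rho_i=Na_i+i$. Order the monomials $y^a$ of each degree totally, refining the order given by $\sum_i\rho_i^2$. Fix $a$, and rename the indices so that $\rho_1>\cdots>\rho_N$. Let
\begin{gather*}
W_k=\{j:\rho_k-N<\rho_j<\rho_k\},\\
g_k(T)=T^{\chi(a_k=0)}\prod_{j\in W_k}(T-x_j),\qquad r_k=\sum_{i\le k}g_k(x_i).
\end{gather*}
We claim that $r_ky^a$ lies in $\mathfrak I$ modulo $\CC[x]$-multiples of smaller monomials. We use the fact that $\sum_i\phi(x_i,y_i)\in\mathfrak I$ for every polynomial $\phi$ in two variables with coefficients in $\CC[x,y]$ and $\phi(0,0)=0$.

If $a_k=0$, then $W_k=\{j:j>k\}$, and $r_k=\sum_{i=1}^Ng_k(x_i)\in\mathfrak I$. If $a_k>0$, put $Y=\sum_{j\notin W_k}y_j$. In plethystic notation, $\mathfrak I$ contains
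$$\sum_{i=1}^Ng_k(x_i)\,y_i\,e_{k-1}[Y-y_i]
=\sum_{\substack{|S|=k\\ S\cap W_k=\emptyset}}\ \prod_{j\in S}y_j\ \sum_{i\in S}g_k(x_i).$$
Multiply by $y^a/(y_1\cdots y_k)$. Up to an additive constant, the statistic $\sum\rho_i^2$ of the term indexed by $S$ is $2N\sum_{i\in S}(\rho_i-N\chi(i\le k))$. Every $j>k$ outside $W_k$ has $\rho_j<\rho_k-N$. So $S=\{1,\ldots,k\}$ gives the unique largest term, and the claim follows.

At a common zero of $r_1,\ldots,r_N$, the numbers $x_1,\ldots,x_k$ are roots of $g_k$, for every $k$. Indeed, each root of $g_{k-1}$ is either $x_k$ or a root of $g_k$. By induction, $r_k$ is then a positive integer multiple of $g_k(x_k)$, so $g_k(x_k)=0$. Since $g_N$ is $T$ or $1$, there is no common zero other than the origin. Hence $\CC[x]/(r_1,\ldots,r_N)$ has Hilbert series $\prod_k[\deg g_k]_q$.

The Hilbert series of $R_N$ is therefore at most, coefficient by coefficient,
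$$\sum_{a}t^{|a|}\prod_k[\deg g_k]_q=\sum_{\la(f)\subseteq\delta_N}q^{\dinv(f)}t^{\binom N2-|f|}.$$
This equality is the insertion formula of Haglund and Loehr \cite{HaLo05}. The total of the coefficients is $\dim V$, so the surjection \eqref{FL} forces the bound to be attained.
\end{proof}

From now on we identify $R_N$ with $\gr V$. Return to an arbitrary line, and choose $N\ge n$ with $\tau\subseteq\delta_N$. Regard $\NN^n$ as the set of vectors in $\NN^N$ whose first $N-n$ entries vanish. Let $S_n$ and $\CC[x,y]_n$ denote the symmetric group and the polynomial ring on the last $n$ indices. For a lower set $\cL$, define
$$V(\cL)=\operatorname{span}\{z^f:f\in\NN^n,\ \la(f)\in\cL\},\qquad M(\cL)=\gr V(\cL)\subseteq R_N,$$
using the filtration $V(\cL)\cap F_eV$. The space $V(\cL)$ is stable under $S_n$ and under all $\vartheta_i$ and $\partial_i$. So $M(\cL)$ is a bigraded $\CC[x,y]_n\rtimes S_n$-submodule of $R_N$. When $N=n$ it is an ideal.

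\section{The representation theory of paths under a line}

The total dimension of $M(\cL)$ and its $t$-grading are visible from the definition. Our first theorem determines the $q$-grading.

\begin{thrm}\label{main}
For every line and every lower set $\cL$,
$$\Frob M(\cL)=\sum_{\la\in\cL}t^{\binom N2-|\la|}G_\la[X;q].$$
\end{thrm}

\begin{cor}\label{comp}
Consider the classical case, with $N=n$.
\begin{enumerate}
\item Each linear extension of $\trianglelefteq$ gives a chain of bigraded $S_n$-stable ideals from $0$ to $R_n$ with one step for each Dyck path $\la$. The subquotient at that step has Frobenius series $t^{\binom n2-|\la|}G_\la$.
\item Order compositions lexicographically. The spaces
$$K_{\ge\alpha}=M(\{\la:\touch(\la)\ge\alpha\}),\qquad K_{>\alpha}=M(\{\la:\touch(\la)>\alpha\})$$
are ideals of $R_n$, and
$$\Frob(K_{\ge\alpha}/K_{>\alpha})=\nabla C_\alpha.$$
\end{enumerate}
\end{cor}

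\begin{proof}
Part (1) is immediate from Theorem~\ref{main}. If $\la'\trianglelefteq\la$, then by Remark~\ref{classical} the path $\la'$ has no more touch points than $\la$ among its first $i$ rows, for every $i$. Hence $\touch(\la')\ge\touch(\la)$, and the two sets in (2) are lower sets. Now apply Theorem~\ref{main} and \eqref{CM}.
\end{proof}

The two expansions of \cite[\S5]{HMZ12} in the $C_\alpha$ are realized in the same way. The paths with at most $k$ touch points form a lower set, and the resulting filtration of $R_n$ has subquotients $\nabla E_{n,k}$. The paths with $\alpha_1\ge n-k$ give an ideal with Frobenius series $(-q)^{k+1-n}\nabla s_{(n-k,1^k)}$.

\begin{remark}
For $n=3$ the order $\trianglelefteq$ is total, and the chain is as follows, starting from the smallest ideal.
$$\begin{array}{cccl}
\la&(a_1,a_2,a_3)&\touch&\text{subquotient}\\ \hline
\emptyset&(0,1,2)&(3)&t^3s_{111}\\
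(1)&(0,1,1)&(3)&t^2(s_{21}+qs_{111})\\
(2)&(0,1,0)&(2,1)&qt(s_{21}+qs_{111})\\
(1,1)&(0,0,1)&(1,2)&t(s_{21}+qs_{111})\\
(2,1)&(0,0,0)&(1,1,1)&s_3+(q+q^2)s_{21}+q^3s_{111}
\end{array}$$
For instance, the term $qt\,s_{21}$ comes from $z_3^2-z_2^2=(1-\vartheta_1)\partial_1\Delta\in F_1V$.
\end{remark}

Let $M_\tau$ be $M(\{\la:\la\subseteq\tau\})$, with its $y$-degree lowered by $\binom N2-|\tau|$. By Theorem~\ref{main},
$$\Frob M_\tau=\cS_\tau.$$
The operator $\sum_i\partial_i$ kills $\Delta$, and its commutator with $\vartheta_i$ is $\partial_i$. So it maps $F_eV$ to $F_{e-1}V$ and induces $\pol$ on $R_N$. In particular, $\pol$ preserves $M_\tau$. The lowering operator of $R_N$ usually does not, but $M_\tau$ has a lowering operator of its own.

\begin{thrm}\label{gl2}
For every line, the bigrading and the operator $\pol$ extend to a polynomial representation of $GL_2$ on $M_\tau$. It commutes with $S_n$, and the multiplication $\CC[x,y]_n\otimes M_\tau\to M_\tau$ is $GL_2$-equivariant. Consequently
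$$\cS_\tau[X;q,t]=\sum_{\nu,\mu}c_{\nu\mu}\,s_\nu(q,t)\,s_\mu[X]\qquad\text{with all }c_{\nu\mu}\in\NN.$$
\end{thrm}

\begin{remark}
The $2\times4$ rectangle has $n=4$ and $\tau=(1,1)$. The module $M_\tau$ is an $11$-dimensional ideal of $R_4$, coming from the monomials $1$, $z_i$ and $z_iz_j$ with $i<j$. Its character is $s_{22}+s_1(q,t)s_{211}+s_2(q,t)s_{1111}$.

For any rectangle, the highest boxes of $\tau$ are those that meet the diagonal. So the proof of Corollary~\ref{comp} also filters $M_\tau$ by the summands of the compositional rational shuffle theorem \cite{BGLX16,Mel21}. We do not address whether $M_\tau$ is isomorphic to the modules of \cite{Hai02} and \cite{Ma24} in the cases where those exist, apart from $M_{\delta_n}=R_n$.
\end{remark}

We prove Theorem~\ref{main} in Section~\ref{geom} and Theorem~\ref{gl2} in Section~\ref{lef}.

\section{Chains of ideals in the plane}\label{geom}

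Let $A=\CC[u,v]$, and let $I_\la$ be the ideal spanned by the monomials outside $\la$. Call an ideal \emph{punctual} if it contains a power of $(u,v)$. For a punctual ideal $J$, let $\init(J)$ be spanned by the lowest monomials of the elements of $J$. If $\init(J)=I_\la$, then
\begin{equation}\label{rank}
\operatorname{rank}(A_{\ge c}\to A/J)=\#\{\text{boxes of $\la$ of height}\ge c\},
\end{equation}
where $A_{\ge c}$ is the span of the monomials of height $\ge c$. This has two consequences. First, $J$ contains every monomial higher than all the boxes of $\la$. Second, ranks can only drop under specialization, so $\la$ can only decrease in the order $\trianglelefteq$.

Let $\cP_d$ be the variety of chains of ideals
$$uJ_N\subseteq J_0\subset J_1\subset\cdots\subset J_N\subseteq A,\qquad \dim A/J_k=d+N-k.$$
It carries line bundles $L_i=J_i/J_{i-1}$. Put $u=\hat u^{N+1}$. The assignment $J_\bullet\mapsto\bigoplus_{k=0}^N\hat u^kJ_k$ identifies $\cP_d$ with an open and closed part of the fixed locus of a cyclic group of order $N+1$ on a Hilbert scheme of points of the $(\hat u,v)$-plane. So $\cP_d$ is smooth; compare \cite{CGM20}.

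The punctual chains form a projective variety $\cZ_d\subseteq\cP_d$. We divide it into \emph{cells} according to the chain of initial ideals. These are the Bia\l ynicki-Birula cells \cite{BB73} of $\cP_d$ for a one-parameter group that scales $u,v$ with weights in ratio close to $\kappa:1$. Each cell is thus an affine space, and its dimension is the number of tangent weights of positive height at its monomial chain. By \eqref{rank}, the cells can be ordered so that all initial unions are closed. We recall from \cite{ElSt87,Nak99} that the tangent space to the Hilbert scheme at $I_\la$ has two weights for each box,
\begin{equation}\label{tangent}
u^{-a-1}v^{l}\quad\text{and}\quad u^{a}v^{-l-1},
\end{equation}
where $a$ and $l$ are the arm and leg of the box.

Let $\cX_\tau\subseteq\bigsqcup_d\cZ_d$ be the closed subset defined by
$$J_N\supseteq I_\tau,\qquad v^{N-k}\in J_k\quad(0\le k\le N-n).$$
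If $v^m\in J_N$, then $J_N/(v^m)$ is free of rank $m$ over $\CC[u]$. Counting colengths shows that the second condition means $J_k=uJ_N+(v^{N-k})$. So a point of $\cX_\tau$ is an ideal $J\supseteq I_\tau$ together with a complete $v$-stable flag in the $n$-dimensional space $J/(uJ+(v^n))$.

The monomial chains in $\cX_\tau$ correspond to the vectors $f\in\NN^n$ with $\la(f)\subseteq\tau$. Here $J_N=I_{\la(f)}$, and $f_i$ is the $u$-degree of $L_i$. If $c_0\cdots c_{N-1}$ is the labelling attached to $f$ as an element of $\NN^N$, then $L_{c_j}$ is spanned by $u^{\la_j}v^j$. Write $\Omega_f$ for the cell of $f$. By \eqref{low} and the first consequence of \eqref{rank}, the whole cell $\Omega_f$ lies in $\cX_\tau$. Thus $\cX_\tau$ is the union of the $\Omega_f$. By the second consequence,
$$\cX(\cL)=\bigcup_{\la(f)\in\cL}\Omega_f$$
is closed for every lower set $\cL$.

For $\mu\models n$, let $\cX^\mu(\cL)$ be the image of $\cX(\cL)$ under the map $\pi_\mu$ that keeps $J$ and the partial flag of type $\mu$. Its monomial chains correspond to the $S_\mu$-orbits of vectors $f$. We divide it into cells by initial ideals as before.

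\begin{lem}\label{cells}
If $f$ is $\mu$-sorted, then $\pi_\mu$ maps $\Omega_f$ isomorphically onto the cell of the orbit $S_\mu f$. For every $f$,
$$\dim\Omega_f=|f|-\dinv(f).$$
\end{lem}

\begin{proof}
Let $J'\subset J''$ be consecutive ideals of a partial chain. Let $m_1,\ldots,m_k$ be the monomials of $\init(J'')$ outside $\init(J')$, in decreasing order of height. The only subspace between $J'$ and $J''$ whose new initial monomials are $m_1,\ldots,m_i$ is
$$J'+(J''\cap A_{\ge h(m_i)}).$$
It is an ideal, and it varies algebraically on the cell. This proves the first statement.

Apply this with $\mu=(n)$. The sorted vector $f$ of shape $\la$ has $\inv(f)=0$, and $\Omega_f$ is isomorphic to the cell of $I_\la$ in the punctual Hilbert scheme. An unbalanced box has exactly one weight of positive height in \eqref{tangent}, and a balanced box has none. So $\dim\Omega_f=|\la|-\bal(\la)$ for this $f$. It remains to show that $\dim\Omega_f-\inv(f)$ depends only on $\la=\la(f)$.

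In the $(\hat u,v)$-plane, $f$ is the partition with rows $\hat\la_j=(N+1)\la_j+c_j$ for $j<N$, and $\hat\la_j=0$ for $j\ge N$. The tangent weights of $\cP_d$ are the weights \eqref{tangent} of $\hat\la$ in which the exponent of $\hat u$ is divisible by $N+1$. Those in which this exponent is zero have negative height. The others come in pairs
$$u^{-k}v^l,\quad u^kv^{-l-1},\qquad l=\#\{j'>j:\hat\la_{j'}>\hat\la_j-(N+1)k\},$$
one pair for each row $j$ and each $1\le k\le\la_j$. The two legs are equal because the $c_j$ are distinct and nonzero modulo $N+1$.

A pair contributes $1$ to the dimension, unless $l=\lfloor\kappa k\rfloor$, when it contributes $0$. With $j'=j+\lfloor\kappa k\rfloor$, the contribution is therefore
$$\chi\big(\hat\la_{j'}<\hat\la_j-(N+1)k\big)+\chi\big(\hat\la_{j'+1}>\hat\la_j-(N+1)k\big).$$
The first term depends on the labels only if $j'<N$ and $\la_{j'}=\la_j-k$. In that case $0<h_j-h_{j'}<1$, and the term is $\chi(c_j>c_{j'})$. The second depends on the labels only if $j'+1<N$ and $\la_{j'+1}=\la_j-k$. In that case $0<h_{j'+1}-h_j<1$, and the term is $\chi(c_{j'+1}>c_j)$.

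Every pair of rows whose heights differ by less than $1$ arises exactly once in this way. The rows $j\ge n$ are the highest, by \eqref{low}, and have the smallest labels, so they give no inversions. Hence the terms that depend on the labels add up to $\inv(f)$.
\end{proof}

We now turn cycles into polynomials. Let $\GG=\CC^*$ scale $u$ with weight $\hbar$ and fix $v$. A punctual ideal fixed by $\GG$ is monomial, so each cell contains exactly one fixed point. We use equivariant Chow groups $A^\GG_k$, indexed by dimension and with complex coefficients; see \cite{Bri97}. Multiplication by $\hbar$ lowers $k$ by one.

Let $Y$ be a closed union of cells. The classes of the cell closures generate $A_*^\GG(Y)$ over $\CC[\hbar]$. By the localization theorem, the fixed points form a basis once $\hbar$ is inverted. So the cell closures are a basis over $\CC[\hbar]$. Setting $\hbar=1$, we regard $A_k^\GG(Y)$ as a subspace of the vector space $\CC Y^\GG$ with basis the fixed points. This subspace has as a basis the closures of the cells of dimension at least $k$. In particular,
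\begin{equation}\label{strict}
A_k^\GG(Y)=A_k^\GG(\cZ_d)\cap\CC Y^\GG\qquad\text{for a closed union of cells }Y\subseteq\cZ_d.
\end{equation}
The groups $A_k^\GG(\cZ_d)$ do not depend on $\kappa$, although the cells do.

Let $\cX$ be the variety $\cX_{\delta_N}$ of the classical case with $N$ rows, and put $\cX_d=\cX\cap\cZ_d$. It is defined by $J_N\supseteq(u,v)^{N-1}$ and $v^N\in J_0$, so it contains every $\cX_\tau$ with $\tau\subseteq\delta_N$. Sending the fixed point $f$ to $z^f$ identifies $\CC\cX_d^\GG$ with $V_d$.

\begin{prop}\label{FG}
We have $F_eV_d=A^\GG_{d-e}(\cX_d)$.
\end{prop}

\begin{proof}
Put $F'_e=\bigoplus_dA^\GG_{d-e}(\cX_d)$. By Lemmas~\ref{upper} and~\ref{cells}, the spaces $F_eV$ and $F'_e$ have the same dimension. So it suffices to prove that $F_eV\subseteq F'_e$, and this follows from four observations.

(a) \emph{$\Delta\in F'_0$.} For $d=\binom N2$, the variety $\cX_d$ is the full flag variety of $(u,v)^{N-1}/(u,v)^N$, which has dimension $d$. Its class is $\sum_fz^f/\prod_{i<j}(f_j-f_i)$, summed over the permutations $f$ of $\delta_N$. This is a nonzero multiple of $\Delta$.

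(b) \emph{$\vartheta_iF'_e\subseteq F'_{e+1}$.} The operator $\vartheta_i$ is the cap product with $c_1(L_i)$.

(c) \emph{$F'_e$ is stable under $S_N$.} For $1\le i<N$, consider the $\mathbb P^1$-bundle over $\cX$ of all subspaces $J'$ strictly between $J_{i-1}$ and $J_{i+1}$. Such a subspace is an ideal exactly when the map $v:J'/J_{i-1}\to J_{i+1}/J'$ vanishes. This map is a $\GG$-invariant section of the relative tangent bundle. Pull a class back to the bundle, apply the localized Chern class of the section, and push forward by replacing $J_i$ with $J'$. This is a $\CC[\hbar]$-linear operator that preserves dimension.

We evaluate it on the fixed point $f$. If $f_i\ne f_{i+1}$, the section vanishes on the fiber, and we get the sum of its two fixed points. If $f_i=f_{i+1}$, then $v$ acts on $J_{i+1}/J_{i-1}$ as a nonzero nilpotent, and the section has a double zero at $f$. In both cases the result is $z^f+z^{s_if}$, where $s_i=(i,i+1)$. So $1+s_i$ preserves $F'_e$.

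(d) \emph{$\partial_iF'_e\subseteq F'_e$.} Work in $\bar A=A/(v^N)$, where $J_0=uJ_N$. The natural map $L_1\to\bar A/u\bar A=\CC[v]/(v^N)$ lands in $\CC v^{N-1}$, because $v$ kills $L_1$. So it is an invariant section of $L_1^{-1}$. Where it vanishes we have $J_1\subseteq u\bar A$, and
$$J_1\subset\cdots\subset J_N\subset u^{-1}J_1$$
is a point of $\cX_{d-1}$. The localized Chern class followed by this pushforward maps $A^\GG_k(\cX_d)$ to $A^\GG_{k-1}(\cX_{d-1})$. It sends $z^f$ to $-f_1z^{(f_2,\ldots,f_N,f_1-1)}$; when $f_1=0$ the section is nonzero at $f$, and the result is $0$. This operator is $-\partial_1$ followed by a permutation of the variables, so (c) gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $Y=\cX(\cL)\cap\cZ_d$ and $Y^\mu=\pi_\mu(Y)$. Apply \eqref{strict} to $Y$, with the slope of the given line, and to $\cX_d$, with the classical slope. Together with Proposition~\ref{FG}, this gives
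\begin{equation}\label{key}
V(\cL)\cap F_eV_d=A^\GG_{d-e}(Y).
\end{equation}
By Lemma~\ref{cells}, pushforward maps this space onto $A^\GG_{d-e}(Y^\mu)$. The dimension of the latter is the number of $\mu$-sorted $f$ with $\la(f)\in\cL$, $|f|=d$ and $\dinv(f)\le e$.

On fixed points, pushforward sends $f$ to its $S_\mu$-orbit. It therefore has the same kernel as averaging over the permutation action of $S_\mu$. So the number just found is the dimension of the $S_\mu$-invariants of \eqref{key}. After the sign twist in \eqref{FL}, this says that
$$\langle\Frob M(\cL),e_\mu\rangle=\sum_{\substack{\la(f)\in\cL\\ f\ \mu\text{-sorted}}}q^{\dinv(f)}t^{\binom N2-|f|}.$$
The $e_\mu$ span the symmetric functions of degree $n$, so \eqref{emu} completes the proof.
\end{proof}

\section{The action of $GL_2$}\label{lef}

Let $R(d,k)$ be the part of $R_N$ of bidegree $(d-k,\binom N2-d)$. By Proposition~\ref{FG},
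$$R(d,k)=A^\GG_k(\cX_d)/A^\GG_{k+1}(\cX_d)=A_k(\cX_d),$$
the ordinary Chow group. By \eqref{key}, the elements of $M_\tau$ are represented by cycles on $\cX_\tau$. We will compare different values of $d$ by integrating Chern classes.

Let $\cH=\CC[\xi_1,\ldots,\xi_N,P_1,P_2,\ldots]$, with $\deg\xi_i=1$ and $\deg P_j=j$. Interpret $\xi_i$ as $c_1(L_i)$ and $P_j$ as $j!\operatorname{ch}_j(A/J_N)$. Integration defines a linear map
$$\iota:R(d,k)\longrightarrow\cH_k^*,$$
whose target does not depend on $d$. For $g\in\cH$, let $g(f)$ be its value at
$$\xi_i=f_i,\qquad P_j=\sum_i\sum_{0\le a<f_i}a^j.$$
This is the restriction of the equivariant class $g$ to the fixed point $f$, at $\hbar=1$. Suppose that $m\in R(d,k)$ is represented by $\sum_fm_fz^f\in A_k^\GG(\cX_d)$. Then $\sum_fm_fg(f)$ is zero when $\deg g<k$, and equals $\iota(m)(g)$ when $g\in\cH_k$.

Let $\epsilon_i$ be the $i$th unit vector. For $f_i>0$, the number $g(f-\epsilon_i)$ is the value at $f$ of
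\begin{equation}\label{shift}
g\big(\xi-\epsilon_i;\ P_1-(\xi_i-1),\ P_2-(\xi_i-1)^2,\ldots\big).
\end{equation}

\begin{lem}\label{inj}
The map $\iota$ is injective on each $R(d,k)$.
\end{lem}

\begin{proof}
The adjoint of $\vartheta_i$ is multiplication by $\xi_i$. The adjoint of $\partial_i$ sends $g$ to $\xi_i$ times \eqref{shift}. Both raise degrees by at most one, so the kernels of $\iota$ form an ideal of $R_N$. If this ideal is nonzero, it meets the socle.

By Haiman's operator theorem \cite{Hai02}, the diagonal harmonics are generated from the Vandermonde determinant in $x$ by the commuting operators $\partial/\partial x_i$ and $\sum_iy_i(\partial/\partial x_i)^j$, $j\ge1$. They are therefore spanned by derivatives of alternating harmonics. Dually, the socle of $R_N$ is alternating. So it suffices to prove that $\iota$ is injective on alternating elements.

The proof of Theorem~\ref{main}, with $\mu=(N)$, shows that $J_\bullet\mapsto J_N$ maps the alternating part of $R(d,k)$ isomorphically onto the $k$th Chow group of a closed union of cells of the punctual Hilbert scheme. That group injects into the homology of the punctual Hilbert scheme, which is also the homology of the Hilbert scheme of $d$ points in the plane. The cohomology ring of the latter is generated by the Chern classes of $A/J_N$ \cite{ElSt93}. So polynomials in the $P_j$ detect every nonzero alternating element.
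\end{proof}

\begin{remark}
It follows that $\sum_fm_fz^f\in V_d$ lies in $F_eV$ if and only if $\sum_fm_fg(f)=0$ for all $g\in\cH$ of degree less than $d-e$. This condition is unchanged when zeros are prefixed to the vectors $f$. So $M_\tau$ depends only on $\tau$ and $n$.
\end{remark}

\begin{lem}\label{T}
There is an operator $\mathsf T$ on $\cH_k^*$, independent of $d$, such that
$$\iota(\pol\,m)=(d+\mathsf T)\,\iota(m)\qquad\text{for all }m\in R(d,k).$$
\end{lem}

\begin{proof}
The operator $\pol$ maps $R(d,k)$ to $R(d-1,k)$ and is induced by $\sum_i\partial_i$. The adjoint of $\sum_i\partial_i$ sends $g\in\cH_k$ to the function $\sum_if_i\,g(f-\epsilon_i)$. Write
$$g(\xi;P_1-\eta,P_2-\eta^2,\ldots)=\sum_{j\ge0}\eta^jg_j,\qquad g_j\in\cH_{k-j},\quad g_0=g.$$
By \eqref{shift}, that function is
$$\sum_{j\ge0}g_j(f)\sum_if_i^{\,j+1}+g'(f),$$
where $g'\in\cH$ has degree at most $k$, depends linearly on $g$, and does not depend on $d$. On vectors with $|f|=d$ we have
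$$\sum_if_i^{\,j+1}=d+\sum_{b=1}^j\binom{j+1}{b}P_b(f).$$
Substituting gives a polynomial of degree at most $k$. Its part of degree $k$ is the sum of $d\,g$, of $\sum_{j\ge1}(j+1)P_jg_j$, and of the degree $k$ part of $g'$. Only the first of these involves $d$.
\end{proof}

The last ingredient fills the gap between $\tau$ and $\delta_N$ with points.

\begin{lem}\label{add}
Let $b=\binom N2-|\tau|$. For every $m\in M_\tau\cap R(d,k)$ there is an element $m'\in R(d+b,k)$ with $\iota(m')=\iota(m)$.
\end{lem}

\begin{proof}
For any partition $\sigma\subseteq\delta_N$, let $\cX[\sigma]\subseteq\cX$ be defined by $J_N\supseteq I_\sigma$. The element $m$ is represented by a cycle on $\cX[\tau]$. Let $\sigma\ne\delta_N$, and let $Y\subseteq\cX[\sigma]\cap\cX_d$ be an irreducible closed subvariety of dimension $k$. We will find a partition $\sigma^+\subseteq\delta_N$ with one more box than $\sigma$, and a $k$-cycle on $\cX[\sigma^+]\cap\cX_{d+1}$ with the same image under $\iota$ as $Y$. Doing this $b$ times proves the lemma.

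Give $u$ and $v$ the weights $N$ and $N+1$. The monomials of degree less than $N$ have distinct weights, and each is lighter than all monomials of larger degree. Let $\gamma$ be the lightest monomial of $I_\sigma$. It has degree at most $N-2$, and $\sigma^+=\sigma\cup\{\gamma\}$ is a partition contained in $\delta_N$.

For $\varepsilon\ne0$, let $\mathfrak m_\varepsilon$ be the ideal of the point $(\varepsilon^N,\varepsilon^{N+1})$. Intersecting every ideal of a chain with $\mathfrak m_\varepsilon$ gives a copy $Y_\varepsilon\subseteq\cP_{d+1}$ of $Y$. The bundles $L_i$ are unchanged, and $A/J_N$ gains a trivial summand. So each $g\in\cH_k$ has the same integral over $Y_\varepsilon$ as over $Y$. The closure of this family in $\cP_{d+1}\times\mathbb A^1$ is flat over $\mathbb A^1$. It is also proper, because the Hilbert--Chow morphism is proper. Its fiber over $0$ is therefore a $k$-cycle $Y_0$ with the same integrals.

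For every monomial $\gamma'\in I_{\sigma^+}$, the chains in $Y_\varepsilon$ satisfy
$$\gamma'-\varepsilon^{a}\gamma\in J_N,\qquad v^N-\varepsilon^{a'}u\gamma\in J_0,$$
where $a$ and $a'$ are the differences of the weights of the two monomials. Both are positive. So the chains in $Y_0$ satisfy $J_N\supseteq I_{\sigma^+}$ and $v^N\in J_0$, and hence lie in $\cX[\sigma^+]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gl2}]
Let $m\in M_\tau$ have bidegree $(a+p,a)$ with $p\ge0$, and suppose that $\pol^pm=0$. We show that $m=0$. Define $d$ and $k$ by $a=|\tau|-d$ and $a+p=d-k$, so that $m\in R(d,k)$. Take $m'$ as in Lemma~\ref{add}. By Lemma~\ref{T},
$$\iota(\pol^{\,p+b}m')=\prod_{i=d-p+1}^{d+b}(i+\mathsf T)\ \iota(m)=\prod_{i=d+1}^{d+b}(i+\mathsf T)\ \iota(\pol^pm)=0.$$
So $\pol^{\,p+b}m'=0$, by Lemma~\ref{inj}. But $m'$ has bidegree $(a+p+b,a)$ in the finite-dimensional $GL_2$-module $R_N$, and $\pol^{\,p+b}$ is injective in that bidegree. Hence $m'=0$. Then $\iota(m)=0$, and so $m=0$.

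Thus $\pol^p$ maps bidegree $(a+p,a)$ of $M_\tau$ injectively to bidegree $(a,a+p)$. By Theorem~\ref{main} and \eqref{sym}, the two spaces have the same dimension, so the map is bijective. This is the hard Lefschetz property. It implies that $\pol$ and the grading $\deg_y-\deg_x$ extend uniquely to an $\mathfrak{sl}_2$-triple. Let $\mathsf f$ be its lowering operator. By uniqueness, $\mathsf f$ commutes with $S_n$ and preserves total degree. All bidegrees are nonnegative, so we obtain a polynomial representation of $GL_2$.

In $\operatorname{End}(M_\tau)$ we have $[\pol,x_i]=y_i$ and $[\pol,y_i]=0$. So $y_i$ is a highest weight vector of weight $1$, or is zero. The element $x_i-[\mathsf f,y_i]$ has weight $-1$ and is killed by $\operatorname{ad}\pol$, so it is zero. Hence $[\mathsf f,y_i]=x_i$ and $[\mathsf f,x_i]=0$, and multiplication is equivariant. Decomposing $M_\tau$ under $GL_2\times S_n$ gives the stated expansion of $\cS_\tau$.
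\end{proof}

\end{document}
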